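# Perpetual stability in minimally superintegrable Hamiltonian systems under arbitrary perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we consider Hamiltonian systems with $n+1$ degrees of freedom whose integrable part depends on only $n$ actions, the remaining degree of freedom ranging over a closed surface. We prove that if the integrable part satisfies Rüssmann's non-degeneracy condition, then every sufficiently small $C^r$ perturbation has a positive measure set of orbits along which these actions stay nearly constant for all time. Arnold's theorem on properly degenerate systems and its extensions require the perturbation to remove the degeneracy. Here only smallness is assumed, and Rüssmann's condition cannot be weakened. As a consequence, no convex billiard close to the ball in $\mathbb R^3$ is ergodic. We obtain the same conclusion for arbitrary small perturbations of the Euler top and of spatial central fields with non-constant apsidal angle.

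## 1 Introduction

An integrable Hamiltonian system is called properly degenerate, or superintegrable, if it has fewer frequencies than degrees of freedom. It is minimally superintegrable if exactly one frequency is missing. The free rigid body, a particle in a central field in space, and the billiard in a three-dimensional ball are of this type.

By the KAM theorem, no small perturbation of a non-degenerate integrable system is ergodic. Degenerate systems can behave differently. Katok [17] approximated independent oscillators, and geodesic flows of compact rank one symmetric spaces, by systems that are ergodic on every energy level.

The basic stability result in the properly degenerate case is due to Arnold [1]. It gives a positive measure set of invariant tori when the perturbation removes the degeneracy, that is, when its average over the fast angles is integrable and has a twist. Weaker conditions of this kind were found by Féjoz [13], Chierchia and Pinzari [7], and Han, Li and Yi [15]. Mazzocco [20] treated generic analytic perturbations of the Euler top, and Hanßmann [16] discussed minimally superintegrable systems in general; see also [3, 12]. These results all impose a condition on the perturbation, and the admissible size of the perturbation depends on how well the condition is satisfied. They therefore do not cover a neighbourhood of the unperturbed system. Nekhoroshev estimates [5] need no such condition, but hold only for a finite time.

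The situation for billiards is similar. Lazutkin [19] proved that a smooth planar billiard with positive curvature is never ergodic. In higher dimensions only ellipsoids have caustics [14], and generically there are orbits whose reflection angle drifts to zero [8]. Invariant tori have been constructed near suitably non-degenerate elliptic closed geodesics of the boundary [18]. To our knowledge, it has remained open whether the ball in $\mathbb R^3$, or the Euler top, can be approximated by ergodic systems as in Katok's examples.

In the present study we show that this is impossible. For minimally superintegrable systems, perpetual stability on a set of positive measure requires no condition on the perturbation other than smallness.

The proof is an iteration. At each step, either the averaged system has enough twist for a KAM argument, or it is replaced by a much more accurate superintegrable approximation. The torus action of the new approximation may be far from the old one, so the changes of variables need not converge.

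Several ingredients come from earlier work. Alternatives between non-degeneracy and continued normalization appear in [9, 11]. Absorbing resonances by large changes of variables is an idea of Eliasson [10]. The divergence of the period at a saddle is a well-known source of twist [4, 6]. What we need is a version of this last fact with polynomial bounds and no assumption on the critical points (Proposition 4.7).

Section 2 introduces the non-degeneracy condition and our conventions for estimates. The main results are stated in Section 3, and the main theorem is proved in Section 4. Section 5 contains the applications and Section 6 a short discussion. Two technical lemmas are proved in the appendix.

## 2 Non-degeneracy and tame estimates

Let $(M,\sigma)$ be a real analytic symplectic manifold of dimension $2n+2$, and let $B\subset\mathbb R^n$ be open and connected. Let $I:M\to B$ be a proper real analytic submersion with connected fibres, whose components are in involution and generate a free action of $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$. The quotients $I^{-1}(a)/\mathbb T^n$ are diffeomorphic to a closed surface $\Sigma$. The unperturbed Hamiltonian is $h\circ I$, with $h$ real analytic on $B$.

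**Definition 2.1.** The function $h$ is *Rüssmann non-degenerate* if the image of $\nabla h$ lies in no linear hyperplane. It is *$(\mu,\Lambda)$-non-degenerate* at $y$ if
$$\max_{|\alpha|\le\mu}|\partial^\alpha\langle\xi,\nabla h\rangle(y)|\ge|\xi|/\Lambda\qquad\text{for all real vectors }\xi .$$

**Remark 2.2.** If $h$ is Rüssmann non-degenerate, every open subset of $B$ contains a point where $h$ is $(n,\Lambda)$-non-degenerate for some $\Lambda$; compare [25]. Indeed, let $E_j(y)$ be the span of the vectors $\partial^\alpha\nabla h(y)$, $|\alpha|\le j$. On a smaller ball the dimensions of $E_0,\dots,E_{n+1}$ are constant, and $E_j=E_{j+1}$ for some $j\le n$. Then $E_j$ is constant and contains $\nabla h$, so $E_j=\mathbb R^n$.

We work in a fixed compact set $M_0\subset M$, using a finite analytic atlas of a neighbourhood of $M_0$ and its complexification. A real analytic function is *$\Lambda$-bounded* on a set if, at each point of the set, it extends holomorphically to the complex ball of radius $1/\Lambda$ and has modulus at most $\Lambda$ there. For maps into $M$ we use a fixed analytic embedding of $M$ in a Euclidean space.

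Throughout, $\lambda$ is a large parameter, and we use the following conventions.

- *Tame* means $\lambda^C$-bounded, and $A\lesssim A'$ means $A\le\lambda^CA'$.
- *Near* a set means on its $\lambda^{-C}$-neighbourhood.
- A *tame submersion* is a tame map whose differential has a right inverse of norm $\lesssim1$.
- The exponents $C$ depend only on $n$, on the index $\mu$, and on exponents already fixed. **They never depend on the accuracy exponents $K,K_1,N$ used below.** The lower bound on $\lambda$ may depend on everything, so a multiplicative constant depending on $N$ can be replaced by $\lambda$.

By Cauchy's estimates, tameness is preserved by a bounded number of the following operations: algebraic operations, differentiation, composition, division by a function $\gtrsim1$, the implicit function theorem with inverse Jacobian $\lesssim1$, and flows for a sufficiently short time $\lambda^{-C}$.

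Suppose that $\pi$ is a tame submersion near a compact component $Y$ of $\pi^{-1}(a)$. Lifting radial segments shows that, over a sufficiently small ball of radius $\lambda^{-C}$, the component of the preimage containing $Y$ is a trivial bundle. Its fibre over $a'$ lies at distance $\lesssim|a'-a|$ from $Y$. We always restrict submersions in this way.

**Lemma 2.3.** *Let $h$ be tame and $(\mu,\lambda^C)$-non-degenerate on a ball of radius at most $1$, with $\mu\ge1$. For $\xi\ne0$ and $0<\beta<1$, the subset where $|\langle\xi,\nabla h\rangle|<\beta|\xi|$ has measure $\lesssim\beta^{1/\mu}$.*

*Proof.* This is a simple form of [22, Theorem 17.1]. Cover the ball by $\lesssim1$ cubes, on each of which one directional derivative of $\langle\xi,\nabla h\rangle$, of order $j\le\mu$, is $\gtrsim|\xi|$. The case $j=0$ is trivial. If $j\ge1$ and $|u^{(j)}|\ge c$ on an interval, divided differences show that $\{|u|<\beta\}$ has measure at most $C_j(\beta/c)^{1/j}$. Now apply Fubini's theorem. ∎

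The next lemma allows us to divide a function by its size on a fibre without losing tameness.

**Lemma 2.4.** *Let $\pi$ be a tame submersion with compact fibres over a ball, let $u$ be tame, and fix $b'>0$. There is $\delta=\lambda^{-C}$ such that, for every $N$ and large $\lambda$, the following holds for all $a$ in the ball outside a set of measure $\lambda^{-b'}$. On the complex $\delta$-neighbourhood of $\pi^{-1}(a)$,*
$$|u|\le\lambda\Big(\max_{\pi^{-1}(a)}|u|+\lambda^{-N}\Big).$$

The proof is given in Appendix A.1.

## 3 Main results

An orbit is *quasi-periodic* if it has the form $t\mapsto u(t\omega)$ with $u:\mathbb T^d\to M$ continuous and $d\le n+1$. We call $H$ *reversible* if there is an analytic antisymplectic involution $\iota$ such that $H\circ\iota=H$, $I\circ\iota=I$, and $\iota(x)\notin\mathbb T^n\cdot x$ for all $x$.

**Theorem 3.1.** *There is an integer $r=r(n)$ with the following property. Let $h$ be Rüssmann non-degenerate, and let $V$ be an open ball with closure in $B$. Then there is $\varepsilon>0$ such that, for every $f$ with $\|f\|_{C^r}<\varepsilon$, the Hamiltonian $H=h\circ I+f$ satisfies:*

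(i) *The points whose orbits remain in $I^{-1}(V)$ for all $t\in\mathbb R$ form a set of positive Liouville measure.*

(ii) *If $\Sigma$ is not a sphere, or if $H$ is reversible, then a positive measure set of these orbits is quasi-periodic.*

The norm is taken on a fixed compact neighbourhood of $I^{-1}(\overline V)$.

**Remark 3.2.** For products $M=B\times\mathbb T^n\times\Sigma$, Rüssmann's condition is also necessary for (i). The argument is that of Sevryuk [24]. Suppose $\langle\xi,\nabla h\rangle\equiv0$ with $\xi\neq0$. Choose $k\in\mathbb Z^n\setminus\{0\}$ and a matrix $A$ arbitrarily close to the identity such that $Ak$ is parallel to $\xi$. For the Hamiltonian $h(AI)+\varepsilon\cos\langle k,\varphi\rangle$, the angle $\langle k,\varphi\rangle$ is constant and $\dot I=\varepsilon k\sin\langle k,\varphi\rangle$. Hence almost every orbit leaves $I^{-1}(V)$.

The theorem also has a version on each energy level.

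**Corollary 3.3.** *Let $n\ge2$, and let $S$ be a connected open part of a regular level $\{h=e\}$ on which the vectors $\nabla h$ span $\mathbb R^n$. Let $V$ be an open set meeting $S$. For every sufficiently $C^r$-small $f$, the orbits in $\{H=e\}$ that remain in $I^{-1}(V)$ for all time have positive measure in that level. In particular, the flow on $\{H=e\}$ is not ergodic.*

**Corollary 3.4.** *There is an integer $r'$ for which the following statements hold.*

(i) *Let $A\subset(0,\pi/2)$ be an open interval. In every convex body of $\mathbb R^3$ sufficiently $C^{r'}$-close to the unit ball, a positive measure set of billiard trajectories has all its reflection angles in $A$. In particular, no billiard sufficiently close to the ball is ergodic.*

(ii) *Consider an analytic central field in $\mathbb R^3$ having, at energy $e$, a connected family of bounded non-circular, non-radial orbits with non-constant apsidal angle. No sufficiently $C^{r'}$-small perturbation is ergodic at energy $e$.*

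(iii) *Consider a rigid body with a fixed point whose moments of inertia are not all equal. In any $C^{r'}$ potential on $SO(3)$, its motion is non-ergodic on every sufficiently high energy level.*

Both corollaries are proved in Section 5. To prove Theorem 3.1, we first establish a refinement theorem for integrable approximations of $H$.

## 4 Refinement theorem for integrable approximations

In this section $H$ is fixed, with a given bound on its $C^r$ norm. The letters $I$ and $h$ now denote the data of an approximation, which change from step to step.

**Definition 4.1.** A *$(\lambda,K)$-model of index $\mu$* consists of a connected open set $U\subset M_0$, analytic functions $I:U\to\mathbb R^d$ and $J:U\to\mathbb R$ in involution, a vector $m\in\mathbb R^d$ with $|m|\le\lambda$, a ball $Q\subset\mathbb R^d$ of radius $1/\lambda$, and a function $h$ on $Q$, such that:

(M1) $(I,J)$ generates an action of $\mathbb T^{d+1}$ on $U$. The functions $I,J$ and the action are $\lambda$-bounded.

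(M2) The map $\pi=I-mJ$ is proper from $U$ onto $Q$. Both $dI$ and $d\pi$ have right inverses of norm at most $\lambda$.

(M3) $h$ is $\lambda$-bounded and $(\mu,\lambda)$-non-degenerate on $Q$.

(M4) $|H-h\circ\pi|\le\lambda^{-K}$ on $U$.

We require the model to be of one of three kinds:

- *isotropic*: $d=n$ and $J\equiv0$;
- *circular*: $d=n$, $dI_1\wedge\dots\wedge dI_n\wedge dJ\not\equiv0$, and each level set of $(I,J)$ is a single orbit of the action;
- *Lagrangian*: $d=n+1$ and $J\equiv0$.

The *core* is $\pi^{-1}(\frac12Q)$, where $\frac12Q$ is the concentric ball of half the radius. A point $x$ is a *centre* of the model if $\pi(x)$ is the centre of $Q$. The core then contains the ball $B(x,\lambda^{-4})$. The actions are not required to be free.

Put $b=16n+19$. Given $C_*\ge2$, we call a $(\lambda,K)$-model *refinable* if every point of its core, outside a set of measure $\lambda^{-b}$, is a centre of a $(\lambda^{C_*},K)$-model of the same index with domain in $\pi^{-1}(\frac34Q)$.

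**Theorem 4.2.** (i) *For each $\mu\ge1$ there are $C_*$, $K=K_0(\mu)$ and $r$ such that, for large $\lambda$, every Lagrangian $(\lambda,K)$-model of index $\mu$ is refinable by Lagrangian models.*

(ii) *There are $C_*$, $K$ and $r$, depending only on $n$, with the following property. For large $\lambda$, every isotropic or circular $(\lambda,K)$-model of index $n$ either is refinable by models of these two kinds, or contains a positive measure set of quasi-periodic orbits of $H$.*

*If neither the old nor the new model is circular, the new action variables are $I\circ\Phi^{-1}$, where $\Phi$ is symplectic and $|\Phi-\mathrm{id}|\le\lambda^{-K/4}$. In that case $\nabla h$ changes by at most $\lambda^{-K/4}$.*

The proof allows $K$ to be as large as we wish, and we take it large. We first draw the consequences of the theorem.

**Proposition 4.3.** *For large $\lambda$, a model as in Theorem 4.2 contains a positive measure set of complete orbits of $H$. If no circular model occurs under repeated refinement, these orbits can be taken quasi-periodic.*

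For Lagrangian models the proof uses only Theorem 4.2(i).

*Proof.* We may assume that the second alternative in (ii) never occurs. Put $\lambda_0=\lambda$ and $\lambda_{j+1}=\lambda_j^{C_*}$. Let $G_0$ be the core of the given model. Its measure is at least $\lambda^{-8n-9}$.

Suppose that $G_j$ is covered by the cores of a family $\mathcal F_j$ of at most $\lambda_j^{8n+9}$ models with parameter $\lambda_j$. Remove their exceptional sets from $G_j$, and call the result $G_{j+1}$. Let $\mathcal F_{j+1}$ consist of refining models centred at the points of a maximal $\lambda_{j+1}^{-4}$-separated subset of $G_{j+1}$. This continues the induction. The total measure removed is at most $\sum_j\lambda_j^{-8n-10}$, so $G_\infty=\bigcap_jG_j$ has positive measure.

Let $y\in G_\infty$. By König's lemma there is a sequence of models in $\mathcal F_j$, each refining the preceding one, with $y\in\pi_j^{-1}(\frac34Q_j)$. Let $\gamma_j$ be the orbit of $h_j\circ\pi_j$ through $y$. It stays in a fibre of $\pi_j$, hence in $\pi_0^{-1}(\frac34Q_0)$.

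Interpolating (M4) with the bounds on second derivatives gives
$$|X_H-X_{h_j\circ\pi_j}|\le\lambda_j^{C-K/2}\quad\text{along }\gamma_j .$$
By Gronwall's inequality for the fixed Lipschitz field $X_H$, the curves $\gamma_j$ converge to the $H$-orbit of $y$ on bounded time intervals. This orbit therefore stays in a compact subset of $U$.

If no model is circular, then $\gamma_j(t)=u_j(t\omega_j)$, where $u_j(\theta)=\theta\cdot y$ for the $j$-th action and $\omega_j=\nabla h_j(I_j(y))$. The last assertion of Theorem 4.2 shows that $u_j$ converges uniformly and $\omega_j$ converges. Thus the orbit is quasi-periodic. ∎

Theorem 3.1(i) follows. Choose $a\in V$ as in Remark 2.2, fix a large $\lambda$, and put $\varepsilon=\lambda^{-K}$. The unperturbed data over $B(a,1/\lambda)$ then form an isotropic model. Part (ii) of Theorem 3.1 is completed at the end of Section 4.4.

### 4.1 Outline of the proof of Theorem 4.2

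We first average $H$ over the non-resonant angles of the model. The result is invariant under a torus of dimension $n$ or $n+1$. In the first case one slow degree of freedom remains. Section 4.2 shows that it either has twist or gives rise to an additional circle action. Section 4.3 converts these possibilities into new models, and Section 4.4 combines the estimates.

The averaging step is as follows. For $j=(k,l)\in\mathbb Z^d\times\mathbb Z$ put $\xi_j=k-lm$. When $J\equiv0$ we use only the action of $\mathbb T^d$ and take $l=0$.

**Lemma 4.4.** *For a $(\lambda,K)$-model there is $\kappa=\lambda^C$ with the following property. Let $a\in\frac12Q$ and $\beta=\lambda^{-C}$, and let $\Gamma$ be $\{0\}$ or the set of integer points on a line through $0$. Assume*
$$|\langle\xi_j,\nabla h(a)\rangle|\ge\beta\qquad(j\notin\Gamma,\ |j|\le\kappa).\tag{4.1}$$
*Let $K$ be sufficiently large, $N\ge K$ and $r\ge N+2$. On a complex $\lambda^{-C}$-neighbourhood of $\pi^{-1}(a)$ there are a real analytic symplectic map $\Phi$ and a real analytic function $R$, with $|\Phi-\mathrm{id}|,|R|\le\lambda^{-K/2}$, such that*
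$$|H\circ\Phi-h\circ\pi-R|\le\lambda^{-N}$$
*at real points. The function $R$ is invariant under the subtorus annihilated by $\Gamma$.*

The proof is given in Appendix A.2.

### 4.2 Twist or rotation

Here $I$ is a tame submersion generating a tame $\mathbb T^n$-action, and $W$ is a tame invariant function. Average the metric over the action, and let $v$ be the norm of the restriction of $dW$ to $\ker dI$. If $v(x)>0$, let $T(x)$ be the first positive time at which the $W$-orbit of $x$ returns to $\mathbb T^n\cdot x$.

The usual proof of the Carathéodory–Darboux theorem gives tame charts $(\varphi,I,z)$ in which $\sigma=dI\wedge d\varphi+dz_1\wedge dz_2$. A *slice* is a disc on which $\varphi$ and $I$ are constant. The set of $\theta$ for which $\theta\cdot x$ lies in a given slice is $\lambda^{-C}$-separated. Hence a torus orbit meets a slice in at most $p_0$ points, where $p_0\lesssim1$.

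**Lemma 4.5.** *Given $P=\lambda^C$, there are $\eta_0,\rho_0$ of the form $\lambda^{-C}$ with the following property. If $0<v(x)\le\eta_0$ and $T(x)\le P$, then $x$ lies in a tame chart $(\varphi,I,z)$, $|z|<\rho_0$, with $|z(x)|<\rho_0/2$, in which*
$$W=c(I)\pm\tfrac12|z|^2\quad\text{(elliptic chart)},\qquad\text{or}\qquad W=c(I)+z_1z_2\quad\text{(saddle chart)}.$$
*In this chart $|z|\lesssim v\lesssim|z|$ and $\dot z=\varrho^{-1}(\partial_2W,-\partial_1W)$, where $\varrho(I,z)>0$ and $\varrho^{\pm1}$ are tame.*

*Proof.* Let $X$ be the reduced vector field on the slice through $x$, with $x$ at the origin. Put $X_0=X(0)$, $A=DX(0)$ and $\tau=p_0P$. We claim that $|\det A|>\tau^{-2}$ if $\eta_0$ is small enough.

Suppose not. Since $\operatorname{tr}A=0$, we have $A^2=s^2\,\mathrm{Id}$, where $s^2=-\det A$ and $|s|\tau\le1$. For $0<t\le\tau$ it follows that $|e^{tA}|\lesssim1$. The matrix $S(t)=\int_0^te^{t'A}dt'$ satisfies
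$$|S(t)|\lesssim t,\qquad\det S(t)=\Big(\frac{2\sinh(st/2)}s\Big)^2\ge\frac{t^2}2 .$$
Thus $|S(t)X_0|\gtrsim t|X_0|$. For small $\eta_0$, variation of constants and a continuity argument give
$$|z(t)|\lesssim t|X_0|,\qquad|z(t)-S(t)X_0|\lesssim t|X_0|^2\qquad(0<t\le\tau).$$
So $z(t)$ stays in the slice and $z(t)\ne0$ for these times.

On the other hand, the $p_0+1$ points $z(iT(x))$, $0\le i\le p_0$, lie on one torus orbit. Two of them coincide, so $z(t)=0$ for some $0<t\le\tau$. This proves the claim.

The implicit function theorem now gives a tame family of non-degenerate critical points, parametrized by $I$, at distance $\lesssim v(x)$ from $x$. The Morse lemma with parameters provides the chart. It is tame because it uses only Taylor's formula and a matrix square root. ∎

Put $F=(I,W)$. A compact regular component of a level of $F$ is a Liouville torus. Its period lattice lies in $\mathbb R^n\times\mathbb R$, contains $2\pi\mathbb Z^n\times\{0\}$, and projects onto $T\mathbb Z$ in the last factor. The Liouville volume of the torus is therefore $c_0T$, where $c_0$ is the covolume of the periods lying in $\mathbb R^n\times\{0\}$. We have $1\lesssim c_0\le(2\pi)^n$. These periods correspond to a finite subgroup of $\mathbb T^n$, so they are constant in continuous families of tori.

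**Lemma 4.6.** *Let $L$ be a Liouville torus with $v\gtrsim1$ and $T\lesssim1$. Then $T\gtrsim1$, and the flow of $W$ is tame near $L$ for times $\lesssim1$. Moreover, there is a tame vector $\Pi(F)=(\theta(F),T(F))$ of periods of the nearby tori, and $\langle\Pi,dF\rangle$ is closed.*

*Proof.* Cover an orbit segment by a chain of $\lesssim1$ tame symplectic charts $(F,u)$ with $\sigma=dF\wedge du$. The joint flow is translation in $u$. The transition maps have the form $(F,u)\mapsto(F,u+s(F))$ with $s$ tame. Under composition the shifts $s$ add, so their sum is tame. After shrinking the range of $F$ by a power of $\lambda$, nearby complex orbits pass through the same charts. This proves tameness of the flow.

The joint flow at a period $(\theta_0,T_0)$ of $L$, with $T_0$ the return time, also has the form $(F,u+s(F))$. Here $s$ vanishes on $L$, and $\langle s,dF\rangle$ is closed because the map is symplectic. Take $\Pi=(\theta_0,T_0)-s$.

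Finally, the charts show that every nonzero period has length $\gtrsim1$. Hence the covolume $c_0T$ is $\gtrsim1$. ∎

**Proposition 4.7.** *Let $Y=I^{-1}(a)$ be compact and connected, and suppose $\max_YW-\min_YW\ge1$. Then at least one of the following holds.*

(a) *Near some Liouville torus in $Y$ there is a function $J$ such that $(I,J)$ is a tame submersion generating a tame $\mathbb T^{n+1}$-action, and $W=E(I,J)$ with $E$ tame and $|E_{JJ}|\gtrsim1$.*

(b) *Near $Y$ there is a tame function $J$ such that $(I,J)$ generates a tame $\mathbb T^{n+1}$-action whose orbits are the level sets of $(I,J)$. Moreover, $W=E(I,J)$ with $E$ tame on $\{a\}\times J(Y)$, and $W|_Y$ has exactly two critical orbits, a non-degenerate maximum and a non-degenerate minimum.*

*Proof.* *Step 1: a regular torus.* We use an elementary case of Yomdin's quantitative Sard theorem [26]. Cover $Y$ by the saturations of $\lesssim1$ slices, and divide the slices into squares of side $\sqrt\eta$. On a square, let $q$ be the quadratic Taylor polynomial of $W$. The set $\{v\le\eta\}$ lies in the convex set $\{|\nabla q|\le\lambda^C\eta\}$, on which $W$ varies by $\lesssim\eta^{3/2}$. Therefore $W(\{v\le\eta\})$ has measure $\lesssim\sqrt\eta$.

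For a suitable $\eta=\lambda^{-C}$, the values whose entire level satisfies $v>\eta$ thus have measure at least $1/2$. By the coarea formula, one such level $\{W=e_0\}$ has Liouville volume $\lesssim1$. A component $L_{e_0}$ of it is a torus with $v>\eta$ and $T\lesssim1$. It continues to a family $L_e\subset Y$, with $v\ge\eta/2$ for $|e-e_0|\le\delta_0=\lambda^{-C}$.

*Step 2: the ends of the family.* Apply Lemma 4.5 with $P=T(e_0)+\max_YW-\min_YW$. Choose negative powers $\eta_1,\eta_2,\eta_3$ of $\lambda$, in this order, each sufficiently small compared with all preceding quantities. Increase $e$ until, at $e=e_+$, the minimum of $v$ on $L_e$ first equals $\eta_3$. Then $e_+\ge e_0+\delta_0$.

Suppose that $|T'(e)|\ge1$ somewhere in $[e_0,e_+]$. At the first such value $T\le P$, so Lemma 4.6 applies. Define $J$ by
$$2\pi\,dJ=\langle\Pi,dF\rangle.\tag{4.2}$$
Its flow at time $t$ is the joint flow at $t\Pi/2\pi$, so it is tame and $2\pi$-periodic. Since $E_J=2\pi/T$ and $E_{JJ}=-4\pi^2T'/T^3$, we obtain (a).

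Assume from now on that $|T'|<1$ on $[e_0,e_+]$. Then $T\le P$, and every point of $L_{e_+}$ with $v\le\eta_1$ lies in an elliptic or saddle chart. The critical value $c=c(a)$ of this chart satisfies $0<|e_+-c|<\delta_0$. We must have $c>e_+$. Otherwise $c\in(e_0,e_+)$, and following the level curves in the chart would give $\min_{L_e}v\to0$ as $e\downarrow c$.

We claim that an elliptic chart occurs. Suppose that all these charts are saddle charts. Let $\chi$ be a smooth cutoff function of $v^2/\eta_2^2$, equal to $1$ for $v\le\eta_2/2$ and supported in $\{v<\eta_2\}$. Integrating over one return time, write
$$T(e)=\oint(1-\chi)\,dt+\oint\chi\,dt .$$
Let $Z=\nabla(W|_Y)/v^2$. By the volume formula preceding Lemma 4.6, the derivative of the first term is $\oint\operatorname{div}((1-\chi)Z)\,dt$, where the divergence refers to Liouville measure on $Y$. Its modulus is $\lesssim1$, with an exponent independent of $\eta_3$.

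Call a *passage* a component of $\{t\in\mathbb R/T\mathbb Z:v<\eta_1\}$ that meets $\{v\le\eta_2\}$. Each passage lasts a time $\gtrsim1$, so there are $\lesssim1$ passages. Each follows a hyperbola branch in one saddle chart. It contains the whole support of $\chi$ on that branch, because this support lies in a connected arc $|z|\lesssim\eta_2$, on which $v<\eta_1$.

Put $\epsilon=e-c<0$ and $\psi=\chi\varrho$. Replacing $z$ by $-z$ if necessary, the contribution of a passage is
$$t(\epsilon)=\int_0^\infty\psi(x,\epsilon/x)\,\frac{dx}x .$$
Differentiating and substituting $y=\epsilon/x$ gives
$$\epsilon\,t'(\epsilon)=-\int_{-\infty}^0\partial_2\psi(\epsilon/y,y)\,dy=-\psi(0,0)+O(\lambda^C|\epsilon|^{1/2}).$$
For the last estimate, split the integral at $|y|=|\epsilon|^{1/2}$. Thus
$$t'(\epsilon)\ge\lambda^{-C}|\epsilon|^{-1}-\lambda^C,$$
again with exponents independent of $\eta_3$. One passage has $|\epsilon|\lesssim\eta_3^2$. For small $\eta_3$ we obtain $T'(e_+)>1$, a contradiction.

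Hence $L_{e_+}$ is the saturation of a small circle around a maximum in an elliptic chart.

*Step 3: the circle action.* Repeat Step 2 for decreasing $e$. Unless (a) holds, we reach a small circle around a minimum, at a value $e_-$. The tori $L_e$, $e_-\le e\le e_+$, together with the two saturated discs, form an open and closed subset of $Y$. They therefore fill $Y$. So $W|_Y$ has exactly two critical orbits and has connected level sets. Since $v\gtrsim1$ outside the two elliptic charts, the same is true on the fibres near $Y$.

Continue $\Pi$ along $[e_-,e_+]$. Locally it differs by a constant from the vector of Lemma 4.6. Thus $d\Pi$ is tame, and so is $\Pi$.

In an elliptic chart, $\varrho X_W$ rotates $z$ at unit speed. The angles $\varphi$ and the original time are obtained by integrating tame functions along this rotation. Hence the flow of $W$ is tame there for times $\lesssim1$. One full turn gives a tame period vector $\widetilde\Pi(I,z)$. It is invariant under rotations of $z$, so it is a tame function of $(I,z_1^2+z_2^2)$, and therefore of $F$.

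On the overlap, $\widetilde\Pi=p\,\Pi+\text{const}$ for a positive integer $p$. Since $T\gtrsim1$ there, we have $p\lesssim1$. Consequently $\Pi$ extends to a tame function on $\{a\}\times W(Y)$, with $T\gtrsim1$ throughout.

Now (4.2) defines $J$ near $Y$, with a tame $2\pi$-periodic flow. Inverting $J$ with respect to $W$ gives $E$. The levels of $F$ are connected, so they are single orbits. This proves (b). ∎

The same local analysis describes invariant functions in a circular model.

**Lemma 4.8.** *In a circular model let $Y=\pi^{-1}(a)$, where $a\in\frac34Q$, and let $\delta=\lambda^{-C}$.*

(i) *Within distance $\delta$ of each point of $Y$ there is a point where $d(I,J)$ has a right inverse of norm $\lesssim1$.*

(ii) *Let $R$ be $\mathbb T^{n+1}$-invariant, holomorphic and bounded by $w$ on the complex $\delta$-neighbourhood of $Y$. Then $R=p(\pi,J)$ near $Y$, where $p$ is holomorphic and bounded by $w$ on a complex $\lambda^{-C}$-neighbourhood of $\{a\}\times J(Y)$.*

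*Proof.* Apply Lemma 4.5 to $W=J$, for which $T\le2\pi$. Saddles are impossible because the flow is periodic. Points with $v>0$ are dense, so the conclusion also covers points with $v=0$. Hence each point of $Y$ either satisfies $v\gtrsim1$, or lies in an elliptic chart at distance much smaller than $\delta$ from the critical set. This gives (i).

At a point of the first type, $(I,J)$ is part of a tame coordinate system, and $R$ depends only on these coordinates. At a point of the second type, $R$ is independent of $\varphi$ and invariant under rotations of $z$. It is then a holomorphic function of $(I,z_1^2+z_2^2)$, that is, of $(I,J)$.

In both cases we get a germ $p$, bounded by $w$ on a ball of radius $\lambda^{-C}$. The germ depends only on the value of $J$ on $Y$, because the levels are single orbits. These germs continue one another along the interval $J(Y)$, and so define one function on a convex neighbourhood of $\{a\}\times J(Y)$. ∎

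### 4.3 Construction of the new models

The next two lemmas will be applied to $H\circ\Phi$, which we denote here by $H$. A model for $H\circ\Phi$ is carried by $\Phi$ to a model for the original Hamiltonian, with the same error and with tame bounds.

Let $K_1$ be a prescribed exponent, and let $N$ be sufficiently large in terms of $K_1$. An *accurate model* is an isotropic or circular model of index $n$ that satisfies (M1)–(M3) with $\lambda^C$ in place of $\lambda$, and has error at most $\lambda^{-K_1}$.

We say that the construction *terminates* if, near some torus orbit,
$$|H-g(I,J)|\le\lambda^{-N},$$
where $(I,J)$ is a tame submersion generating a tame $\mathbb T^{n+1}$-action, and $g$ is tame and $(D,\lambda^D)$-non-degenerate at that orbit. Here $D$ may depend on $K_1$, but not on $N$.

On a smaller neighbourhood such data form a Lagrangian $(\Lambda,K_0(D))$-model of index $D$, with $\Lambda=\lambda^{C(D)}$, provided $N\ge C(D)K_0(D)$. Once Theorem 4.2(i) is proved, Proposition 4.3 shows that termination yields a positive measure set of quasi-periodic orbits.

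**Lemma 4.9.** *Let circular data satisfy (M1)–(M3), with tame bounds and index $n$, near $Y=\pi^{-1}(a)$. Suppose*
$$|H-h(\pi)-p(\pi,J)|\le\lambda^{-N},$$
*where $p$ is holomorphic and $|p|\le\lambda^{-C_1}$ on a complex $\lambda^{-C}$-neighbourhood of $\{a\}\times J(Y)$. If $C_1$ is sufficiently large and $K_1\ge C_1$, then either the construction terminates, or every point of $Y$ is a centre of an accurate circular model. The tameness exponents of these models do not depend on $C_1$.*

*Proof.* Put $g(y,J)=h(y)+p(y,J)$ and $\Delta=J(Y)$. Choose $\rho=\lambda^{-C}$ so that $g$ is holomorphic and $\lesssim1$ on the $\lambda\rho$-neighbourhood of $\{a\}\times\Delta$. By Cauchy's estimates, $g(\cdot,J)$ is $(n,\lambda^C)$-non-degenerate at the real points of the $3\rho$-neighbourhood.

Let $K_2=K_1+C_2$, with $C_2$ a sufficiently large fixed exponent. Call $J_0\in\Delta$ *flat* if some $q\in\mathbb R^n$ satisfies
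$$|g_J-\langle q,g_y\rangle|\le\lambda^{-K_2}$$
on the polydisc of radius $2\rho$ about $(a,J_0)$.

Suppose first that every $J_0$ is flat. Cauchy's estimates and non-degeneracy in $y$ give $|q|\lesssim\lambda^{-C_1}$. They also show that the vectors $q$ attached to points at distance at most $\rho$ differ by $\lesssim\lambda^{-K_2}$. Since $|\Delta|\lesssim1$, a single $q$ works on the $\rho$-neighbourhood of $\{a\}\times\Delta$, with error $\lesssim\lambda^{-K_2}$.

Fix $J_0\in\Delta$ and integrate along $s\mapsto(y+qs,J-s)$. Near $\{a\}\times\Delta$ this gives
$$|g(y,J)-g(y+q(J-J_0),J_0)|\lesssim\lambda^{-K_2}.$$
Set
$$m'=m-q,\qquad\pi'=\pi+qJ,\qquad h'(y)=g(y-qJ_0,J_0).$$
For large $C_1$, the map $\pi'$ is a tame submersion whose fibres through points of $Y$ lie at distance $\lesssim|q|$ from $Y$. Restricting to small balls gives the required models.

Now suppose that some $J_0$ is not flat. By Lemma 4.8(i), choose $x$ such that $(I,J)$ is a tame submersion at $x$ and $\zeta=(\pi,J)(x)$ is within $\rho$ of $(a,J_0)$. For a unit vector $(\xi,\xi_0)$ put $u=\langle\xi,g_y\rangle+\xi_0g_J$.

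If $|\xi|\ge1/2$, some $y$-derivative of $u$ of order at most $n$ is $\gtrsim1$ at $\zeta$, because $g_J=p_J$ is small. Otherwise $|\xi_0|\ge1/2$, and $|u|\ge\frac12\lambda^{-K_2}$ somewhere on the polydisc of radius $3\rho$ about $\zeta$. On this polydisc the Taylor polynomial of degree $D$ approximates $u$ within $\lambda^{C-D}$. Taking $D>K_2+C$, we find a derivative of $u$ of order at most $D$ whose modulus at $\zeta$ is at least $\lambda^{-K_2-1}$.

The change from $(\pi,J)$ to $(I,J)$ is linear and tame in both directions. After increasing $D$, the construction terminates. ∎

**Lemma 4.10.** *Let isotropic data satisfy (M1)–(M3), with tame bounds and index $n$, near $I^{-1}(a_0)$. Suppose*
$$|H-h(I)-R|\le\lambda^{-N},$$
*where $R$ is invariant, holomorphic and bounded by $\lambda^{-C_1}$ on a complex $\lambda^{-C}$-neighbourhood of this fibre. There is $\rho=\lambda^{-C}$ with the following property. Given $b'$, if $C_1$ is sufficiently large and $K_1\ge C_1$, then either the construction terminates, or every point of $\{|I-a_0|<\rho\}$ outside a set of measure $\lambda^{-b'}$ is a centre of an accurate model. The tameness exponents of these models do not depend on $C_1$.*

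*Proof.* Let $s$ be a tame section of $I$ over $B(a_0,2\rho)$. Add $R\circ s$ to $h$ and subtract $R\circ s\circ I$ from $R$. Then $h$ remains non-degenerate, and $R$ vanishes somewhere on each fibre.

Let $a$ lie outside the exceptional set of Lemma 2.4, applied with an exponent so large that the preimage of this set has measure at most $\lambda^{-b'}$. Put $Y=I^{-1}(a)$ and $w=\max_Y|R|$.

If $w\le\lambda^{-K_1-2}$, then $|R|\le2\lambda^{-K_1-1}$ near $Y$. Thus $(I,h)$ gives an accurate isotropic model centred on $Y$.

Otherwise $W=R/w$ is tame near $Y$ by Lemma 2.4, with exponents independent of $w$. Its oscillation on $Y$ is at least $1$, so Proposition 4.7 applies. In case (b), use Lemma 4.9 with $m=0$ and $p=wE$. This is allowed because $w\le2\lambda^{-C_1}$.

In case (a), put $g=h(I)+wE(I,J)$. For a unit vector $(\xi,\xi_0)$ let $u=\langle\xi,g_I\rangle+\xi_0g_J$. If $|\xi|\ge\sqrt w$, some derivative of $\langle\xi,\nabla h\rangle$ of order at most $n$ is $\gtrsim\sqrt w$, while the other terms contribute $\lesssim w$. If $|\xi|<\sqrt w$, then
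$$|\partial_Ju|=w\,|\langle\xi,E_{IJ}\rangle+\xi_0E_{JJ}|\gtrsim w .$$
For large $C_1$, the function $g$ is therefore $(n,\lambda^{K_1+C})$-non-degenerate, and the construction terminates. ∎

### 4.4 Proof of Theorem 4.2

Since $\pi$ is a tame submersion, the preimage of a set $A\subset\frac12Q$ has measure $\lesssim\operatorname{Leb}(A)$. Suppose that $|\xi_j|\gtrsim1$ for all $j\notin\Gamma$ with $|j|\le\kappa$. By Lemma 2.3 we can then choose $\beta=\lambda^{-C}$ so that the points of the core where (4.1) fails have measure at most $\frac12\lambda^{-b}$. We discard these points and call the remaining values of $\pi$ *good*.

*Lagrangian models.* Here $\xi_j=k$, and we take $\Gamma=\{0\}$. Apply Lemma 4.4 at a good value $a$. The fibres of $I$ are single orbits, so $R$ is a function of $I$. A tame section shows that this function is holomorphic and at most $\lambda^{-K/2}$ near $a$.

The data $I\circ\Phi^{-1}$ and $h+R$ give models centred at all points of $\pi^{-1}(a)$, with error $\lambda^{-N}$. Choose $C_*$ larger than their tameness exponents, then $K$ large, and then $N\ge C_*K$. This proves (i).

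*Isotropic models.* Again take $\Gamma=\{0\}$. At a good value, Lemma 4.4 provides the hypotheses of Lemma 4.10 if $K$ is large. Cover the good values by $\lesssim1$ balls of radius $\rho/2$ with good centres. Choose $b'$ so that the exceptional sets in these balls have total measure at most $\frac12\lambda^{-b}$. The maps $\Phi$ preserve measure and change $I$ by less than $\rho/2$. Hence either the construction terminates, or we obtain the required models.

*Circular models, resonant case.* Let $\gamma$ be a small negative power of $\lambda$, to be chosen shortly. Suppose that $|\xi_j|<\gamma$ for some $j=(k,l)$ with $0<|j|\le\kappa$. Then $l\ne0$. Let $\Gamma=\mathbb Rj\cap\mathbb Z^{n+1}$.

For $j'=(k',l')\notin\Gamma$ with $|j'|\le\kappa$, the vector
$$l\xi_{j'}-l'\xi_j=lk'-l'k$$
is integral and nonzero. If $\gamma\le1/(2\kappa)$, it follows that $|\xi_{j'}|\ge1/(2\kappa)$. Thus $\beta$ and the neighbourhood in Lemma 4.4 can be chosen **independently of $\gamma$**.

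Define
$$I'=lI-kJ=l\pi-\xi_jJ,\qquad h'(y)=h(y/l).$$
The map $I'$ generates the tame $\mathbb T^n$-action $\theta\mapsto(l\theta,-\langle k,\theta\rangle)$. This subtorus is annihilated by $\Gamma$, so it preserves $R$. For small $\gamma$, the map $I'$ is a tame submersion with compact fibres close to those of $\pi$. The function
$$R'=h\circ\pi-h'\circ I'+R$$
is invariant under this action. On a complex neighbourhood independent of $\gamma$, it satisfies $|R'|\lesssim\gamma+\lambda^{-K/2}$.

We now argue as in the isotropic case, using $(I',h',R')$. The number of balls, the exponent $b'$ and the required exponent $C_1$ are all independent of $\gamma$. We fix $\gamma$ so small that $|R'|\le\lambda^{-C_1}$ for large $K$.

*Circular models, non-resonant case.* With this $\gamma$, suppose that $|\xi_j|\ge\gamma$ for all $0<|j|\le\kappa$. Take $\Gamma=\{0\}$ and choose $\beta$ accordingly. At a good value, Lemma 4.4 gives a $\mathbb T^{n+1}$-invariant $R$. By Lemma 4.8, $R=p(\pi,J)$ with $|p|\le\lambda^{-K/2}$. For large $K$, Lemma 4.9 applies to the fibre through $\Phi^{-1}(y)$, for every $y$ over that good value.

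*Choice of constants.* The tameness exponents of all the accurate models have now been fixed, independently of $K,K_1,N$. Choose $C_*$ larger than all of them. Next choose $K$ large enough for the smallness conditions above, and put $K_1=C_*K$. After shrinking its ball, an accurate model is a $(\lambda^{C_*},K)$-model.

The value of $K_1$ determines $D$, and part (i) determines $K_0(D)$. Finally choose $N$, and then $r$, large enough for Lemma 4.4 and for the terminating case. This proves (ii). The last assertion of the theorem follows from the bounds on $\Phi$ and $R$ in Lemma 4.4. ∎

*Proof of Theorem 3.1(ii).* By Proposition 4.3, it suffices to exclude circular models. Starting from isotropic models, they can arise only through case (b) of Proposition 4.7. Until that happens, the actions are conjugate to the original one, so $Y/\mathbb T^n\cong\Sigma$. Case (b) gives a Morse function on $\Sigma$ with two critical points, and hence $\Sigma$ is a sphere.

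If $H$ is reversible, Appendix A.2 shows that every $\Phi$ can be chosen to commute with $\iota$, with $R\circ\iota=R$. Thus, in every model, $\iota$ preserves $I$ and $W$ and preserves no torus orbit. In case (b) it would preserve the unique orbit where $W|_Y$ is maximal, which is impossible. ∎

## 5 Applications

### 5.1 A fixed energy level

We prove Corollary 3.3 by replacing $H$ with a Hamiltonian all of whose levels are equivalent to $\{H=e\}$.

The principal bundle $M\to M/\mathbb T^n$ has, on each surface $I^{-1}(a)/\mathbb T^n$, the same real Chern class $c\in\mathbb R^n$. Since $n\ge2$ and $\nabla h$ spans $\mathbb R^n$ on $S$, analyticity gives $a\in S\cap V$ and $\nu\perp c$ with $\langle\nu,\nabla h(a)\rangle\ne0$.

Over a small ball about $a$, pair a connection form with $\nu$. The resulting curvature is exact on the quotient. Subtracting a basic primitive gives a closed one-form whose value on $X_{I_i}$ is $\nu_i$. With the appropriate sign, its symplectic dual generates a local symplectic flow $\psi^s$ satisfying $I\circ\psi^s=I+s\nu$.

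Define $G$ and $g$ implicitly by
$$H(\psi^{-G(x)}x)=e,\qquad h(y-g(y)\nu)=e .$$
Then $g$ is analytic, $G-g\circ I$ is $C^r$-small, and $G\circ\psi^s=G+s$. On $S$, the gradient of $g$ is a nonzero multiple of $\nabla h$. Hence $g$ is Rüssmann non-degenerate.

Apply Theorem 3.1 to $G$ over a much smaller ball. By Fubini's theorem, some level $\{G=s\}$, with $s$ small, contains a positive measure set of confined orbits. The map $\psi^{-s}$ carries them to orbits in $\{G=0\}=\{H=e\}$ that stay in $I^{-1}(V)$. On this level $G$ and $H$ have the same orbits, up to parametrization.

For small $V$, the complement of this invariant set also has positive measure in the level. So the flow is not ergodic. ∎

### 5.2 Nearly spherical billiards

Parametrize the boundary radially by $S^2$. The billiard map $F$ is then a symplectic map of a region in $T^*S^2$. Let $G=|p|$ be the norm in the round metric. It generates a free circle action, and its reduced spaces are spheres.

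For the unit ball, $G$ is the cosine of the reflection angle. The billiard map is the time-one map of the flow $\phi^t$ of $h(G)$, where $h'(G)=2\arccos G$.

Fix $0<g_1<g_2<1$ with $\arccos[g_1,g_2]\subset A$, and let $\mathcal A=\{g_1<G<g_2\}$. For a body close to the ball, $\Psi=\phi^{-1}\circ F$ is close to the identity on $\mathcal A$. Since $\mathcal A\cong\mathbb{RP}^3\times(g_1,g_2)$ has no real first cohomology, $\Psi$ has a small generating function in a Weinstein neighbourhood of the diagonal.

Cut off this function and multiply it by a function of time. This gives an isotopy $\Psi_t$ from the identity to a map that equals $\Psi$ on a slightly smaller region. Its Hamiltonian $k_t$ vanishes near $t=0,1$, and is $C^r$-small if $r'$ is large enough. The isotopy $\phi^t\circ\Psi_t$ is generated by $h(G)+k_t\circ\phi^{-t}$, which extends periodically in $t$.

On $\mathcal A\times T^*(\mathbb R/\mathbb Z)$, with $E$ conjugate to $t$, we obtain a small perturbation of $E+h(G)$. The actions are $(G,E/2\pi)$, and the frequency vectors $(h'(G),2\pi)$ span $\mathbb R^2$. Theorem 3.1 gives a positive measure set of orbits confined to the smaller region.

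The motion in $\mathcal A\times\mathbb R/\mathbb Z$ does not depend on $E$. Projecting and passing to the section $t=0$ gives a positive measure set of confined orbits of $F$. This proves Corollary 3.4(i).

### 5.3 Central fields and the rigid body

We use the standard action variables of these two systems; see [2, 12].

For a central field the actions are the radial action and the length of the angular momentum. They generate a free analytic $\mathbb T^2$-action, and $\Sigma$ is the sphere of directions of the angular momentum. The ratio of the two frequencies is the apsidal angle divided by $\pi$. If it is non-constant at energy $e$, Corollary 3.3 applies. This proves Corollary 3.4(ii).

If the perturbation is a potential, then $(x,p)\mapsto(x,-p)$ is a reversing involution, because it reverses the angular momentum. Theorem 3.1(ii) then gives a positive measure set of quasi-periodic motions in the phase space.

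For the Euler top with kinetic energy $H_0$, consider a connected region where the angular momentum $\mathbf m$, viewed in the body, describes a non-stationary closed curve. There is again a free analytic $\mathbb T^2$-action, with $\Sigma$ the sphere of spatial directions of the angular momentum.

The frequency ratio is determined by the rotation angle of the body during one period $T$ of $\mathbf m$. Modulo $2\pi$, this angle is $2H_0T/|\mathbf m|$ minus the solid angle enclosed by $\mathbf m$ [21]. On $\{H_0=1\}$, the period tends to infinity at the separatrix or, for a symmetric body, at the circle of equilibria. Hence the ratio is non-constant, and Corollary 3.3 applies.

Rescaling the momenta identifies the level $\{H_0+\mathcal V=e\}$ with $\{H_0+\mathcal V/e=1\}$. For large $e$ the perturbation $\mathcal V/e$ is small. This proves Corollary 3.4(iii).

## 6 Discussion

We have shown that, when one degree of freedom is degenerate, Rüssmann's condition on the unperturbed Hamiltonian alone prevents ergodicity under all small perturbations. For product phase spaces it is exactly the condition for the stability property of Theorem 3.1(i).

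Three questions are not settled here. First, the stable set has positive measure, but we do not prove that it fills most of the phase space, since the construction may terminate in a very small region. Second, if circular models keep occurring, the proof gives confinement but not quasi-periodicity. Third, Proposition 4.7 relies on the averaged system having one degree of freedom. With two or more degenerate degrees of freedom that system need not be integrable, so our argument does not cover billiards near the ball in $\mathbb R^d$ for $d\ge4$.

## Appendix A

### A.1 Proof of Lemma 2.4

Cover the fibres by tame charts $(y,\zeta)$ with $y=\pi$. Subdivide them into $\lesssim1$ cubes whose side $\rho$ is $1/\lambda$ times the radius of analyticity. On each tripled complex cube, $u$ differs by at most $\lambda^{-N}$ from a Taylor polynomial
$$P(y,\zeta)=\sum_\alpha P_\alpha(y)(\zeta/\rho)^\alpha$$
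of degree $D=D(N)$.

A nonzero polynomial $q$ of one variable and degree at most $D$ can satisfy $|q'|>|q|/\delta$ only within distance $D\delta$ of a root. Apply this on coordinate lines to all the $P_\alpha$ and all their derivatives. Outside a set of values $a$ of measure at most $C_D\delta$, we obtain
$$|\partial^\gamma P_\alpha(a)|\le\delta^{-|\gamma|}|P_\alpha(a)|\qquad\text{for all }\alpha,\gamma .$$
Taylor's formula gives $|P_\alpha(y)|\le e^n|P_\alpha(a)|$ on the complex polydisc of radius $\delta$ about $a$.

By equivalence of norms on polynomials of degree at most $D$, the sum $\sum_\alpha|P_\alpha(a)|$ is at most $C_D$ times the maximum of $|P(a,\cdot)|$ on the real cube. This gives the asserted estimate, with a constant $C_D$ in place of $\lambda$.

The total exceptional measure is at most $C_D\lambda^C\delta$. For large $\lambda$ we have $C_D\le\lambda$, so $\delta$ can be chosen independently of $N$. ∎

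### A.2 Proof of Lemma 4.4

We use analytic smoothing in its standard form [23]. A compactly supported $C^r$ function on Euclidean space can be approximated within $O(\lambda^{-r})$ by a real analytic function that is uniformly bounded on the complex strip of width $1/\lambda$. Applied in the analytic embedding of $M$, this gives a tame $H_\lambda$ with $|H-H_\lambda|\le\lambda^{-N-1}$.

Let $Y=\pi^{-1}(a)$. The function $P_0=H_\lambda-h\circ\pi$ is tame, and is at most $2\lambda^{-K}$ at real points near $Y$. For large $K$, the two-constants theorem gives $|P_0|\le\lambda^{-2K/3}$ on a complex neighbourhood whose radius is reduced only by a constant factor.

Define
$$\mathcal D(s,\rho)=\{\theta\cdot x:\ |\operatorname{Im}\theta|<s,\ \operatorname{dist}(x,Y)<\rho\},$$
with $\theta$ and $x$ complex. Choose $s=\lambda^{-C}$ so that $\mathcal D(s,s)$ lies in that neighbourhood, and put $\kappa=\lambda/s$. Since $\pi$ is invariant, we can choose $\rho=\lambda^{-C}\le s$ so that the divisors in (4.1) have modulus at least $\beta/2$ on $\mathcal D(s,\rho)$.

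The domain $\mathcal D(s,\rho)$ contains the $\lambda^{-C}\delta$-neighbourhood of $\mathcal D(s,\rho-\delta)$. Moreover, shifting the contour shows that the $j$-th Fourier component $P^{(j)}$ of a function $P$ with respect to the action satisfies
$$\|P^{(j)}\|_{\mathcal D(s-\delta,\rho)}\le e^{-\delta|j|}\|P\|_{\mathcal D(s,\rho)} .$$

We make $N$ steps, decreasing $s$ and $\rho$ at each step by the fraction $1/(2N)$ of their initial values. Start with $R_0=0$. Given the Hamiltonian $h\circ\pi+R_i+P_i$, compose it with the time-one map of
$$\chi_i=\sum_{j\notin\Gamma,\ |j|\le\kappa}\frac{P_i^{(j)}}{\sqrt{-1}\,\langle\xi_j,\nabla h(\pi)\rangle}.$$
This removes the displayed Fourier components to first order. Let $R_{i+1}$ be $R_i$ plus the average of $P_i$ over the subtorus annihilated by $\Gamma$. Taylor's formula and Cauchy's estimates give
$$\|P_{i+1}\|\lesssim(\|R_i\|+\|P_i\|)\,\|P_i\|+e^{-c\lambda/N}$$
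with a constant $c>0$. The factors depending on $N$ have been absorbed in $\lambda$.

For large $K$, induction gives $\|P_i\|\le\lambda^{-2K/3-i}$ and $\|R_i\|\le2\lambda^{-2K/3}$. The composition $\Phi$ of the $N$ maps is defined on $\mathcal D(s/2,\rho/2)$ and satisfies $|\Phi-\mathrm{id}|\lesssim\lambda^{-2K/3}$. Taking $R=R_N$ proves the lemma.

In the reversible isotropic case, replace $H_\lambda$ by $\frac12(H_\lambda+H_\lambda\circ\iota)$. Since $\iota(\theta\cdot x)=(-\theta)\cdot\iota(x)$, an $\iota$-invariant $P_i$ satisfies $P_i^{(j)}\circ\iota=P_i^{(-j)}$. Hence $\chi_i\circ\iota=-\chi_i$, and the flow of $\chi_i$ commutes with $\iota$. By induction, $\Phi$ commutes with $\iota$ and $R\circ\iota=R$. ∎
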